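\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{fact}{Fact}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\ip}[2]{\left\langle {#1},{#2} \right\rangle}
\newcommand{\en}{\mathcal{E}}
\newcommand{\prune}{\operatorname{prune}_{\epsilon}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title{Pruned Eigenvectors and the Multiplicity\\ of the Second Eigenvalue}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the second eigenvalue of a connected graph with $n$
vertices and bounded degree has multiplicity $O(n/\log^{2} n)$. This
improves the bound $O(n/\log\log n)$ of Jiang, Tidor, Yao, Zhang and
Zhao, and it holds for arbitrary positive edge weights. The proof
prunes the small entries of an eigenvector, following Andersen's local
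algorithm for dense subgraphs. We also construct unweighted graphs of
maximum degree 3 whose second eigenvalue has multiplicity
$n^{1-o(1)}$, where earlier constructions gave $\sqrt{n/\log n}$. The
largest possible multiplicity is therefore $n^{1-o(1)}$, and no bound
of the form $O(n^{1-c})$ holds.
\end{abstract}

\section{Introduction}

The largest eigenvalue of a connected graph is simple, but the second
largest may be repeated many times. Bounding this multiplicity in
graphs of bounded degree was the main step in the solution of the
equiangular lines problem for a fixed angle by Jiang, Tidor, Yao, Zhang
and Zhao~\cite{JTYZZ}.

Let $m_{\Delta}(n)$ be the largest multiplicity of the second adjacency
eigenvalue of a connected graph with at most $n$ vertices and maximum
degree at most $\Delta$. Jiang et al.\ proved that
$m_{\Delta}(n)=O(n/\log\log n)$ for fixed $\Delta$, and asked how large
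the multiplicity can be. Haiman, Schildkraut, Zhang and
Zhao~\cite{HSZZ} gave examples with multiplicity of order
$\sqrt{n/\log n}$, and showed that the method behind the upper bound
cannot go below $n/\log\log n$. These are the best bounds we know of.
They leave the exponent of $n$ anywhere between $1/2$ and $1$.

In this paper, we determine the exponent and improve both bounds. For
every fixed $\Delta\geq 3$, we prove that
\[
n\,e^{-O(\sqrt{\log n\log\log n})}
\;\leq\; m_{\Delta}(n) \;\leq\;
O\!\left(\frac{n}{\log^{2} n}\right).
\]

The upper bound does not depend on the edge weights or on the diagonal
of the matrix, so it also covers the Laplacian and the normalized
adjacency matrix. It gives a smaller error term in the equiangular
lines theorem as well. The lower bound is attained by bipartite graphs
which all have the same second eigenvalue, namely $\sqrt{6}$.

Our upper bound comes from an idea in Andersen's local algorithm for
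finding dense subgraphs~\cite{Andersen}. That algorithm runs the power
method from one vertex, and discards every entry that is below
$\epsilon$ times the norm of the vector. At most $1/\epsilon^{2}$
entries survive, however large the graph is, and they retain enough of
the spectral information to reveal a small dense subgraph. We use this
principle in reverse. An eigenvalue of high multiplicity has an
eigenvector with a large entry at some vertex. Pruning this eigenvector
gives a vector of small support that is still large at that vertex and
has low energy. We show that after a suitable rescaling no such vector
exists, except near a few small dense subgraphs, which we delete. The
lower bound uses a separate argument, in which an algebraic graph of
large degree is simulated exactly by an electrical network of degree 3.

Section~\ref{S:prelim} fixes notation and discusses earlier work.
Section~\ref{S:prune} introduces the pruning operation. We prove the
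upper bound and apply it to equiangular lines in Section~\ref{S:upper},
and we give the construction in Section~\ref{S:lower}.

\section{Preliminaries and Related Work}\label{S:prelim}

Let $G=(V,E)$ be a simple graph with $n$ vertices, maximum degree at
most $\Delta$, and adjacency matrix $A$. The eigenvalues of $A$ are
$\lambda_{1}\geq\lambda_{2}\geq\dots\geq\lambda_{n}$. We write $\one$
for the all-ones vector and $J$ for the all-ones matrix. Logarithms are
natural. A vector is {\em $K$-sparse} if it has at most $K$ nonzero
entries.

We work with the following class of matrices, which is familiar from
the work of Colin de Verdi\`ere~\cite{CdV}.

\begin{definition}
A {\em Schr\"odinger matrix} on $G$ is a real symmetric matrix $M$ such
that $M_{uw}<0$ when $uw\in E$, and $M_{uw}=0$ when $u$ and $w$ are
distinct and not adjacent. The diagonal is arbitrary. The {\em energy}
of a vector $x$ is $\en(x)=\ip{x}{Mx}$.
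\end{definition}

The signs of the entries imply $\en(|x|)\leq\en(x)$. Expanding the
squares shows that
\begin{equation}\label{energy}
\en(x)=\sum_{uw\in E}|M_{uw}|\,(x(u)-x(w))^{2}
       +\sum_{u\in V}(M\one)(u)\,x(u)^{2}.
\end{equation}

The main example is $M=\lambda_{2}I-A$. It has at most one negative
eigenvalue, and its kernel is the second eigenspace of $A$. A set of
vertices supports a vector of negative energy exactly when the subgraph
it induces has spectral radius above $\lambda_{2}$. Sparse vectors of
negative energy thus play the part of the small dense subgraphs
in~\cite{Andersen}.

\subsection{Related work}

The proof in~\cite{JTYZZ} removes the few balls with large spectral
radius, removes a net of vertices, and counts closed walks in what
remains. We keep the first of these steps. McKenzie, Rasmussen and
Srivastava~\cite{MRS} obtained the bound $O(n/\log^{1/5-o(1)}n)$ for
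the normalized adjacency matrix of a bounded degree graph, and hence
for the adjacency matrix of a regular one. Balla and
Buci\'c~\cite{BB} obtained improvements when the degree and the second
eigenvalue grow with $n$. Arora, Barak and Steurer~\cite{ABS} used a
large eigenspace to find a small set with poor expansion, which is
close in spirit to our use of pruning.

The examples in~\cite{HSZZ} get their multiplicity from irreducible
representations of a group of symmetries. Schildkraut~\cite{Schildkraut}
showed that the multiplicity can be unbounded even when both the degree
and the second eigenvalue are fixed. Our construction starts from the
point graph of a Wenger graph, whose spectrum was found by Cioab\u{a},
Lazebnik and Li~\cite{CLL}. It also needs small networks with a
prescribed rational resistance. Without a bound on the degree, such
networks follow from Kenyon's tilings of rectangles by
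squares~\cite{Kenyon}.

\subsection{Comparison of exact and approximate multiplicity}

Counting closed walks also bounds the number of eigenvalues within
$O(1/\log n)$ of $\lambda_{2}$. For this larger count, the bound
$O(n/\log\log n)$ is tight~\cite{HSZZ}. A better bound on the
multiplicity must therefore distinguish $\lambda_{2}$ from the
eigenvalues near it. We do so by passing from $M$ to $DMD$ for a
positive diagonal matrix $D$. This preserves the dimension of the
kernel, but it can move the other small eigenvalues far from zero.

\section{Pruning an eigenvector}\label{S:prune}

The pruning step of~\cite{Andersen} cuts off a vector abruptly, which
may cost too much energy for our purpose. We keep the same support, but
spread the cutoff evenly over the logarithmic scales above the
threshold. This is the logarithmic cutoff of classical potential
theory, applied to the values of the vector.

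\begin{definition}
For a vector $f$ with $\|f\|\leq 1$ and a number $\epsilon>0$, let
\[
[\prune(f)](u)=
\begin{cases}
f(u)\log\bigl(|f(u)|/\epsilon\bigr) & \mbox{if } |f(u)|>\epsilon,\\
0 & \mbox{otherwise.}
\end{cases}
\]
\end{definition}

This operation multiplies the large entries by a logarithmic factor.
For a vector in the kernel, no such factor appears in the energy.

\begin{lemma}\label{prunelemma}
Let $M$ be a Schr\"odinger matrix, and let $Mf=0$ with $\|f\|\leq 1$.
Then $\prune(f)$ is $\epsilon^{-2}$-sparse, and
\[
\en(\prune(f))\leq -\sum_{u}(M\one)(u)\,f(u)^{2}.
\]
\end{lemma}

\begin{proof}
Each surviving entry contributes more than $\epsilon^{2}$ to
$\|f\|^{2}$, which proves the first claim. Write $\prune(f)=\eta f$,
where $\eta(u)=\log\max(1,|f(u)|/\epsilon)$ and products of vectors are
taken entrywise. Since $Mf=0$,
\[
\en(\eta f)=\ip{\eta f}{M(\eta f)}-\ip{\eta^{2}f}{Mf}
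=\sum_{uw\in E}|M_{uw}|\,f(u)f(w)\,(\eta(u)-\eta(w))^{2}.
\]
We claim that every edge satisfies
\[
f(u)f(w)\,(\eta(u)-\eta(w))^{2}\leq (f(u)-f(w))^{2}.
\]
This is clear if $f(u)f(w)\leq 0$. Otherwise, write
$f(u)/f(w)=e^{2t}$. Then $|\eta(u)-\eta(w)|\leq 2|t|$, and the right
side equals $4f(u)f(w)\sinh^{2}t$, so the claim follows from
$|t|\leq|\sinh t|$. Summing over the edges gives
\[
\en(\eta f)\leq\sum_{uw\in E}|M_{uw}|\,(f(u)-f(w))^{2}.
\]
To finish, apply equation~\eqref{energy} to $f$, whose energy is zero.
\end{proof}

\section{An upper bound on the multiplicity}\label{S:upper}

To use Lemma~\ref{prunelemma}, we need a lower bound on the row sums of
$M$ and a lower bound on the energy of sparse vectors. The following
procedure provides both. It is only a device for the proof, and need
not be efficient.

\medskip\noindent
\framebox{
\begin{minipage}{.95\textwidth}
{\tt Normalize}$(M,K)$\\
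Input: An integer $K\geq 2$, and a Schr\"odinger matrix $M$ on a
connected graph with more than $N=(\Delta+1)K$ vertices.\\
Output: A Schr\"odinger matrix $M'$ on an induced subgraph $G[V']$.
\begin{enumerate}
\item Choose a maximal collection of $(N+1)$-sparse vectors of negative
energy whose supports are at distance at least 2 from each other.
\item Let $Z$ be the set of vertices within distance 2 of these
supports, and let $V'=V\setminus Z$.
\item For each $v\in V'$, let $c(v)$ be the least energy of a
$K$-sparse vector $x$ that is supported in $V'$ and has $x(v)=1$.
\item Output the matrix $M'_{uw}=M_{uw}/\sqrt{c(u)c(w)}$, indexed by
$V'$.
\end{enumerate}
\end{minipage}
}
\medskip

\begin{theorem}\label{upper}
Let $M$ be a Schr\"odinger matrix on a connected graph, with at most
$j$ negative eigenvalues, where $j\geq 1$. Then for every integer
$K\geq 2$,
\[
\dim\ker M\leq\frac{32\,|E|}{\log^{2}K}+j(\Delta+1)^{3}K.
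\]
In particular, $m_{\Delta}(n)=O(n/\log^{2}n)$ for every fixed $\Delta$.
\end{theorem}

Let $N_{\alpha}(d)$ be the largest number of lines through the origin
of $\mathbb{R}^{d}$ that pairwise meet at the angle $\arccos\alpha$,
and let $\lambda=(1-\alpha)/(2\alpha)$. If $\lambda$ is the spectral
radius of some graph, then $N_{\alpha}(d)$ was found exactly for large
$d$ in~\cite{JTYZZ}. For all other angles, the multiplicity bound of
that paper gives $N_{\alpha}(d)\leq d+O(d/\log\log d)$.

\begin{theorem}\label{lines}
Fix $\alpha\in(0,1)$ such that $\lambda$ is not the spectral radius of
any graph. Then $N_{\alpha}(d)\leq d+O(d/\log^{2}d)$.
\end{theorem}

We prove both theorems in Section~\ref{SS:proofs}.

\subsection{Properties of the normalized matrix}

We first check that few vertices are deleted and that the rescaling is
well defined.

\begin{lemma}\label{deletelemma}
If $M$ has at most $j$ negative eigenvalues, then
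$|Z|\leq j(\Delta+1)^{3}K$. Every nonzero $N$-sparse vector supported
in $V'$ has positive energy. In particular, each minimum $c(v)$ is
attained and is positive.
\end{lemma}

\begin{proof}
Distinct vectors $x,y$ chosen in step 1 satisfy $\ip{x}{My}=0$. So $M$
is negative definite on the span of the chosen vectors, and there are
at most $j$ of them. A ball of radius 2 has at most $\Delta^{2}+1$
vertices, which gives
$|Z|\leq j(\Delta^{2}+1)(N+1)\leq j(\Delta+1)^{3}K$.

Suppose that $x\neq 0$ is $N$-sparse, is supported in $V'$, and has
$\en(x)\leq 0$. We may replace $x$ by $|x|$. Since $G$ is connected and
$n>N$, some vertex $w$ outside the support of $x$ is adjacent to that
support. Then $(Mx)(w)<0$, so $x+t1_{w}$ has negative energy for small
$t>0$. This vector is $(N+1)$-sparse, and its support is at distance at
least 2 from the supports chosen in step 1. This contradicts the
maximality of the collection.
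\end{proof}

We write $\en'$ for the energy of $M'$. Rescaling does not change
supports, so $\en'$ is also positive on nonzero $N$-sparse vectors.

The next lemma is the main step. Its second part says that once the
local capacities $c(v)$ are made equal, the row sums are bounded below,
regardless of the weights. It can be viewed as a finite analogue of
Guivarc'h's theorem that the Green function of a nonamenable group is
finite at the spectral radius (see~\cite{Woess}).

\begin{lemma}\label{scalelemma}
The matrix $M'$ has the following properties.
\begin{enumerate}
\item $x(v)^{2}\leq\en'(x)$ for every $K$-sparse vector $x$ and every
$v\in V'$.
\item $(M'\one)(u)\geq-\deg(u)$ for every $u\in V'$, where $\deg(u)$ is
the degree in $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
After rescaling, the least energy of a $K$-sparse vector with $x(v)=1$
is exactly 1. This proves the first property.

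Let $b_{v}$ be a vector attaining this minimum. We may take
$b_{v}\geq 0$, and the first property gives $b_{v}\leq 1$ everywhere.
By minimality, $M'b_{v}$ vanishes on the support of $b_{v}$, except at
$v$. Off the support it is at most zero, because the off-diagonal
entries of $M'$ are. Therefore
\begin{equation}\label{sub}
(M'b_{v})(v)=\en'(b_{v})=1,
\qquad
(M'b_{v})(w)\leq 0\quad\mbox{for } w\neq v.
\end{equation}

Now fix $u$, and let $S$ consist of $u$ and its neighbors in $V'$. Let
$W$ be the union of the supports of the vectors $b_{v}$ with $v\in S$.
Then $S\subseteq W$ and $|W|\leq N$, so $M'$ is positive definite on
vectors supported in $W$. Hence there is a vector $\psi$ supported in
$W$ such that
\[
\psi=1\mbox{ on }S,\qquad M'\psi=0\mbox{ on }W\setminus S.
\]

We claim that $\psi\geq b_{v}$ for each $v\in S$. Let $z=\psi-b_{v}$,
and split it into its positive and negative parts, $z=z_{+}-z_{-}$.
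Since $b_{v}\leq 1$, the vector $z_{-}$ is supported in
$W\setminus S$. On that set $M'z\geq 0$, by~\eqref{sub}. The vectors
$z_{+}$ and $z_{-}$ are nonnegative with disjoint supports, so
\[
0\leq\ip{z_{-}}{M'z}=\ip{z_{-}}{M'z_{+}}-\en'(z_{-})\leq-\en'(z_{-}).
\]
This forces $z_{-}=0$, as claimed.

Because $z\geq 0$ and $z(v)=0$, we have $(M'z)(v)\leq 0$. Together
with~\eqref{sub}, this shows that $(M'\psi)(v)\leq 1$ for every
$v\in S$. Using this bound at the neighbors of $u$, we obtain
\[
0\leq\en'(\psi)=\sum_{v\in S}(M'\psi)(v)\leq(M'\psi)(u)+\deg(u).
\]
Finally, $(M'\psi)(u)=(M'\one)(u)$, since $\psi=1$ on $S$.
\end{proof}

\subsection{Analysis of the kernel}\label{SS:proofs}

\begin{proof}[{\bf Proof of Theorem~\ref{upper}}]
The bound is trivial if $n\leq(\Delta+1)K$. Otherwise, let $M'$ be the
output of {\tt Normalize}$(M,K)$. Each vector in $\ker M$ that vanishes
on $Z$ gives, after rescaling, a vector in $\ker M'$. Thus
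\begin{equation}\label{restrict}
\dim\ker M\leq\dim\ker M'+|Z|.
\end{equation}

Give $\ker M'$ the inner product $\sum_{u}\deg(u)f(u)g(u)$. We will
show that every unit vector $f$ in this space satisfies
\begin{equation}\label{flat}
|f(v)|\leq\frac{4}{\log K}\quad\mbox{for every }v\in V'.
\end{equation}
All degrees in $G$ are at least 1, so $\|f\|\leq 1$. Let
$x=\prune(f)$ with $\epsilon=K^{-1/2}$. By Lemma~\ref{prunelemma}, the
vector $x$ is $K$-sparse, and Lemmas~\ref{prunelemma}
and~\ref{scalelemma} give
\[
x(v)^{2}\leq\en'(x)\leq-\sum_{u}(M'\one)(u)f(u)^{2}
\leq\sum_{u}\deg(u)f(u)^{2}=1.
\]
If $|f(v)|>K^{-1/4}$, then $|x(v)|\geq\frac14|f(v)|\log K$,
and~\eqref{flat} follows. If $|f(v)|\leq K^{-1/4}$, then~\eqref{flat}
holds because $\log K\leq 4K^{1/4}$.

Let $f_{1},\dots,f_{m}$ be an orthonormal basis of $\ker M'$. The sum
$\sum_{i}f_{i}(v)^{2}$ is the largest value of $f(v)^{2}$ over unit
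vectors $f$, so
\[
m=\sum_{v\in V'}\deg(v)\sum_{i=1}^{m}f_{i}(v)^{2}
\leq 2|E|\cdot\frac{16}{\log^{2}K}.
\]
The stated bound follows from~\eqref{restrict} and
Lemma~\ref{deletelemma}. For the bound on $m_{\Delta}(n)$, take
$M=\lambda_{2}I-A$, $j=1$ and $K=\lceil\sqrt{n}\,\rceil$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{lines}}]
We follow the reduction in~\cite{JTYZZ}. Theorem 2.1 of that paper,
which builds on~\cite{BDKS}, provides a number $\Delta$ depending only
on $\alpha$ with the following property. Given any $n$ equiangular
lines with angle $\arccos\alpha$, one can choose a unit vector on each
line so that the graph $G$ joining the pairs with inner product
$-\alpha$ has maximum degree at most $\Delta$.

The Gram matrix of these vectors is $2\alpha(\lambda I-A+J/2)$. It is
positive semidefinite and has rank at most $d$. So $M=\lambda I-A$ has
rank at most $d+1$ and at most one negative eigenvalue. If $M$ is
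positive semidefinite on a component of $G$, then it is nonsingular
there, since $\lambda$ is not the spectral radius of that component.
At most one component remains, and we apply Theorem~\ref{upper} to it
with $K=\lceil\sqrt{n}\,\rceil$. This gives
$n\leq d+1+O(n/\log^{2}n)$, which implies the theorem.
\end{proof}

\section{A construction with nearly linear multiplicity}\label{S:lower}

We now show that the factor $\log^{2}n$ in Theorem~\ref{upper} cannot
be replaced by a power of $n$.

\begin{theorem}\label{lower}
For every sufficiently large $n$, there is a connected bipartite graph
with at most $n$ vertices and maximum degree 3, whose second eigenvalue
is $\sqrt{6}$ and has multiplicity at least
$n\,e^{-O(\sqrt{\log n\log\log n})}$.
\end{theorem}

We use the language of electrical networks (see~\cite{LP}). An edge has
resistance 1 unless we say otherwise, and an edge of resistance $r$ has
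weight $1/r$ in the Laplacian. A vertex may also carry a real {\em
load}, which is zero by default. The matrix of a network is its
Laplacian plus the diagonal matrix of loads. To {\em eliminate} a set
of vertices is to take the Schur complement of its block. We rely on
the following standard consequence of Sylvester's law of inertia.

\begin{fact}\label{schur}
Eliminating a positive definite block of a symmetric matrix preserves
the dimension of the kernel and the number of negative eigenvalues.
\end{fact}

Fact~\ref{schur} applies to any proper subset of a connected network
that carries no loads. It also applies to a leaf with load $x$ attached
by an edge of resistance $r$, provided that $1+rx>0$. Eliminating such
a leaf adds
\begin{equation}\label{leaf}
\frac{x}{1+rx}
\end{equation}
to the load of its neighbor.

\subsection{Exact simulation of resistors and stars}

\begin{definition}
A {\em wire} is a connected simple graph of maximum degree at most 3
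with two distinguished leaves, called its ends. Its {\em resistance} is
the effective resistance between the ends.
\end{definition}

\begin{lemma}\label{wirelemma}
There is a constant $C$ such that every rational number
$r\geq C\log^{6}(2N)$ with denominator $N$ is the resistance of a wire
with at most $2r$ edges.
\end{lemma}

\begin{proof}
Let $w(r)$ be the least number of edges in a wire whose resistance is
congruent to $r$ modulo 1. That wire has resistance at most $w(r)$. If
$r\geq w(r)$, we can append a path to obtain a wire of resistance
exactly $r$ with at most $2r$ edges. It therefore suffices to prove
that $w=O(\log^{6}(2N))$ on $N^{-1}\Z$. We use the following claim.

\medskip
{\em Suppose that $w\leq W$ on $2^{-b}\Z$, where $W\geq 4$. Let
$T\in 2^{-b}\Z$ with $T\geq 2W$, and let $D=2^{2b+1}T$. Then
$w\leq 17T$ on $D^{-1}\Z$.}
\medskip

To prove the claim, take an integer $0\leq a<D$, and use Lagrange's
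theorem to write $a=a_{1}^{2}+\dots+a_{4}^{2}$. The numbers
$z_{i}=2^{-b}a_{i}$ satisfy $z_{i}^{2}<2T\leq T^{2}/4$, so
$T\pm z_{i}\geq W$. Hence there are wires of resistances $T+z_{i}$ and
$T-z_{i}$ with at most $4T$ edges in total. Join them in parallel, and
add a pendant edge at each end. The result is a wire of resistance
\[
2+\frac{T^{2}-z_{i}^{2}}{2T}=2+\frac{T}{2}-\frac{a_{i}^{2}}{D}.
\]
These four wires in series have resistance $8+2T-a/D$, and at most
$16T+8\leq 17T$ edges. Since $D$ is an integer multiple of $2^{b}$, we
have $2T\in D^{-1}\Z$. So every element of $D^{-1}\Z$ is obtained
modulo 1 as $a$ varies, which proves the claim.

Start with $b=0$ and $W=4$, and apply the claim $s$ times with $T=2W$.
This shows that its hypothesis holds for $b=2^{s}-1$ and
$W=4\cdot 34^{s}\leq 4(b+1)^{6}$. Take the least $s$ for which
$2^{b}\geq N$. Apply the claim once more with $T=2^{c-b}N$, where the
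integer $c\geq 0$ is chosen so that $2W\leq T<4W$. Then $N$ divides
$D$, and so $w\leq 68W=O(\log^{6}(2N))$ on $N^{-1}\Z$.
\end{proof}

Eliminating the center of a star with $Q$ edges of resistance $\rho$
leaves the matrix $(I-J/Q)/\rho$. The next lemma gives a graph of
degree 3 with exactly the same behavior, which we call a {\em hub}.

\begin{lemma}\label{hublemma}
Let $Q=2^{k}$ be sufficiently large, and let $\rho=Q^{12}$. There is a
connected simple graph with maximum degree 3 and $O(Q^{15})$ vertices,
including $Q$ terminals of degree 2, whose Laplacian becomes
$(I-J/Q)/\rho$ when all other vertices are eliminated.
\end{lemma}

\begin{proof}
Let $T$ be the complete binary tree of depth $k$, whose vertices are
the binary strings of length at most $k$. The {\em type} of a nonzero
leaf $y\in\F_{2}^{k}$ is the position of its first 1. Take a copy
$T_{x}$ of $T$ for each $x\in\F_{2}^{k}$, and let the roots be the
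terminals. For each $y$ of type $i$, join leaf $y$ of $T_{x}$ to leaf
$y$ of $T_{x+y}$ by a single {\em link} of resistance $\rho Q/g_{i}$.
We will choose $g_{1},\dots,g_{k}\in[1/2,3/2]$, and then replace the
links by wires.

{\em Reduction to $k$ equations.}
Fix $\xi\neq 0$, and apply the voltage $(-1)^{\xi\cdot x}$ at the root
of each $T_{x}$. By translation symmetry, the voltages in $T_{x}$ are
$(-1)^{\xi\cdot x}$ times those in $T_{0}$. A link at leaf $y$ carries
no current if $\xi\cdot y=0$, and its midpoint has voltage zero if
$\xi\cdot y=1$. So this character is an eigenvector of the reduced
Laplacian. Its eigenvalue is the conductance from the root of $T$ to
ground, when each leaf $y$ with $\xi\cdot y=1$ is grounded through half
of its link.

Let $j$ be the position of the last 1 in $\xi$. The map that replaces
$y_{j}$ by $\xi\cdot y$ defines an automorphism of $T$. It preserves
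types, because it changes $y$ only if $y$ has a 1 before position $j$.
The eigenvalue is therefore $1/\rho_{j}$, where $\rho_{j}$ is the
resistance to ground when the grounded leaves are those with $y_{j}=1$.
Note that $\rho_{j}$ depends only on $g_{1},\dots,g_{j}$. The constant
vector has eigenvalue zero, so it remains to arrange that
$\rho_{1}=\dots=\rho_{k}=\rho$.

{\em Solving the equations.}
The average of $g_{\mathrm{type}(y)}$ over the $Q/2$ leaves with
$y_{j}=1$ is
\[
\sigma_{j}=2^{1-j}g_{j}+\sum_{1\leq i<j}2^{-i}g_{i}.
\]
Setting $\sigma_{0}=g_{0}=1$, we have
$g_{j}-g_{j-1}=2^{j-1}(\sigma_{j}-\sigma_{j-1})$. We may therefore use
the $\sigma_{j}$ as parameters. As long as they lie in the interval
$[1,\rho/(\rho-k)]$, we have $|g_{j}-1|\leq Qk/(\rho-k)\leq 1/2$.
Moreover,
\[
\rho/\sigma_{j}\leq\rho_{j}\leq\rho/\sigma_{j}+k.
\]
The lower bound follows by shorting the edges of $T$. For the upper
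bound, divide a unit flow among the grounded leaves in proportion to
the conductances of their links. Each level of $T$ contributes at most
1 to the energy of this flow, and Thomson's principle applies. Thus
$\rho_{j}\geq\rho$ when $\sigma_{j}=1$, and $\rho_{j}\leq\rho$ when
$\sigma_{j}=\rho/(\rho-k)$. By continuity, we can choose
$\sigma_{1},\dots,\sigma_{k}$ in turn so that every $\rho_{j}$ equals
$\rho$.

{\em The solution is rational.}
Define the size $h$ of a fraction in lowest terms to be the binary
logarithm of the larger of its numerator and denominator, in absolute
value. The result of an arithmetic operation has size at most one more
than the sum of the sizes of its inputs.

Fix $j$, and ground the leaves with $y_{j}=1$. For $i\leq j$, let
$s_{i}$ be the resistance to ground of the branch that leaves the
vertex $0^{i-1}$ through its child $0^{i-1}1$. Discard the subtrees of
this branch that have no grounded leaf. What remains is symmetric on
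each level, and each level has a power of 2 as its number of edges.
Hence $s_{i}=\alpha_{i}+\beta_{i}/g_{i}$ for positive rationals
$\alpha_{i},\beta_{i}$ of size $O(k)$. Let $p_{i}$ be the resistance to
ground of the subtree rooted at $0^{i-1}$. Then
\[
p_{1}=\rho,\qquad
\frac{1}{p_{i}}=\frac{1}{s_{i}}+\frac{1}{1+p_{i+1}}
\quad\mbox{for }i<j,\qquad
p_{j}=s_{j}.
\]
Solving successively for $p_{2},\dots,p_{j}$ and then for $g_{j}$ takes
$O(k)$ arithmetic operations, and uses each of $g_{1},\dots,g_{j-1}$
once. So $g_{j}$ is rational, and
$h(g_{j})\leq\sum_{i<j}h(g_{i})+O(k^{2})$. By induction,
$h(g_{j})=O(k^{2}Q)$.

Each link therefore has a rational resistance between
$\frac23Q^{13}$ and $2Q^{13}$, whose denominator $N$ satisfies
$\log(2N)\leq Q^{2}$ for large $Q$. By Lemma~\ref{wirelemma}, we can
replace it by a wire with $O(Q^{13})$ edges. There are fewer than
$Q^{2}$ links, which gives the bound on the number of vertices.
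\end{proof}

\subsection{The graph and its spectrum}

We assemble the hubs and wires as follows.

\medskip\noindent
\framebox{
\begin{minipage}{.95\textwidth}
{\tt Build}$(q,t)$\\
Input: A sufficiently large power of two $q$, and an integer
$1\leq t<q$.\\
Output: A graph $G$.
\begin{enumerate}
\item Let $Q=q^{2}$, $\rho=Q^{12}$ and $\nu=q(q-t)$. Define $\ell$ by
$4^{\ell}=16\rho$, and let $B=(4^{\ell}-1)/3$ and
$r=B-\rho-(2\rho+1)/\nu$.
\item Let $X$ be the Cayley graph of $\F_{q}^{t+1}$ whose generators
are the vectors $a(1,z,\dots,z^{t})$ with $a,z\in\F_{q}$ and $a\neq 0$.
\item Replace each vertex of $X$ by a hub with $Q$ terminals. For each
edge of $X$, join unused terminals of the two hubs by an edge.
\item For each hub, create a path of $\ell+2$ vertices with loads
$\frac12,\dots,\frac12,-1,1$. Add a wire of resistance $r$ whose ends
are the last vertex of the path and an unused terminal of the hub. Call
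the resulting network $Y$.
\item Subdivide every edge of $Y$ once. Join each vertex $v$ of $Y$ to
the roots of $3-\deg_{Y}(v)$ new complete binary trees. These have
depth 2, except that if $v$ has load $1$, $\frac12$ or $-1$, then one
of them has depth $0$, $1$ or $3$, respectively. Output the underlying
graph.
\end{enumerate}
\end{minipage}
}
\medskip

\begin{proof}[{\bf Proof of Theorem~\ref{lower}}]
The degree of $X$ is $q(q-1)<Q$, so there are enough terminals. We have
$\rho\leq r\leq 6\rho$, and the denominator of $r$ is at most $Q$, so
Lemma~\ref{wirelemma} provides the wire in step 4. The network $Y$ has
maximum degree 3, and its loaded vertices have degree at most 2. Hence
$G$ is well defined, is bipartite, and has maximum degree 3. It has
$O(q^{t+1}Q^{15})$ vertices, which is at most $q^{t+32}$ for large $q$.

We first recall the spectrum of the Laplacian $L_{X}$. Let $\chi$ be a
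nontrivial additive character of $\F_{q}$. The characters of
$\F_{q}^{t+1}$ correspond to the polynomials $P$ of degree at most $t$,
and the eigenvalue belonging to $P$ is
\[
\sum_{z}\sum_{a\neq 0}\bigl(1-\chi(aP(z))\bigr)
=q\cdot|\{z:P(z)\neq 0\}|.
\]
A nonzero $P$ has at most $t<q$ roots. So $X$ is connected, and
therefore $G$ is connected. The least nonzero eigenvalue of $L_{X}$ is
$\nu$, and its multiplicity is $m=(q-1)\binom{q}{t}$. Thus
$L_{X}-\nu I$ has exactly one negative eigenvalue and a kernel of
dimension $m$. We will reduce $\sqrt6\,I-A$ to a positive multiple of
this matrix, using Fact~\ref{schur}.

Eliminate the pendant trees of $G$ from the leaves upward. The pivot at
the root of a tree of depth $i$ is $\sqrt6/\gamma_{i}$, where
$\gamma_{0}=1$ and $\gamma_{i+1}=6/(6-2\gamma_{i})$. The values
$\gamma_{0},\dots,\gamma_{3}$ are $1,\frac32,2,3$, so all pivots are
positive. Next eliminate the subdividing vertices, and multiply the
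matrix by $\sqrt6$. Each edge of $Y$ now has the entry $-1$. The
diagonal entry at $v$ is
\[
6-\deg_{Y}(v)-\sum\gamma_{i}=\deg_{Y}(v)+\sum(2-\gamma_{i}),
\]
where the sums run over the trees attached to $v$. For depths
$0,1,2,3$, the number $2-\gamma_{i}$ equals $1,\frac12,0,-1$. So we
have obtained exactly the matrix of the network $Y$.

By Lemma~\ref{hublemma} and Fact~\ref{schur}, we may replace each hub
of $Y$ by a star with edges of resistance $\rho$, and each wire from
step 4 by an edge of resistance $r$. Eliminate the terminals. The
centers of the stars now form a copy of $X$ with edges of resistance
$2\rho+1$, and each center is joined to its loaded path by a resistance
$\rho+r$.

Eliminate each path starting from its free end, using~\eqref{leaf}. For
$i\leq\ell$, the $i$th vertex has load $x_{i}$ when its turn comes,
where $x_{1}=\frac12$ and $x_{i+1}=\frac12+x_{i}/(1+x_{i})$. By
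induction, $x_{i}=(4^{i}-1)/(4^{i}+2)$. The next vertex then has load
$-1/(1+x_{\ell})$, which is greater than $-1$, and the last vertex has
load $1-1/x_{\ell}=-1/B$. Since $\rho+r<B$, the last pivot is also
positive, and the center of the star receives the load
\[
-\frac{1}{B-\rho-r}=-\frac{\nu}{2\rho+1}.
\]
The remaining matrix is $(L_{X}-\nu I)/(2\rho+1)$. It follows that $A$
has exactly one eigenvalue greater than $\sqrt6$, and that $\sqrt6$ has
multiplicity $m\geq(q/t)^{t}$.

Given $n$, let $\theta=\sqrt{\log n\log\log n}$, let $q$ be the power
of two in $[e^{\theta},2e^{\theta})$, and let
$t=\lfloor\log n/\log q\rfloor-32$. For large $n$ we have $1\leq t<q$,
$q^{t+32}\leq n<q^{t+33}$, and $t\log t\leq\theta$. Then $G$ has at
most $n$ vertices, and
\[
m\geq q^{t}e^{-t\log t}\geq n\,q^{-33}e^{-\theta}=n\,e^{-O(\theta)}.
\qedhere
\]
\end{proof}

\section{Conclusion}

For every fixed $\Delta\geq 3$, the largest second eigenvalue
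multiplicity of a connected graph is $n^{1-o(1)}$, and it is at most
$O(n/\log^{2}n)$ for any choice of weights. We have not determined the
lower order factor: the ratio $n/m_{\Delta}(n)$ lies between
$\Omega(\log^{2}n)$ and $e^{O(\sqrt{\log n\log\log n})}$. Our examples
also depend on having vertices of different degrees, and we do not know
whether regular graphs or Cayley graphs of bounded degree can have
multiplicity $n^{1-o(1)}$.

\begin{thebibliography}{77}

\bibitem{Andersen}
R.~Andersen.
A local algorithm for finding dense subgraphs.
arXiv preprint, (2007).

\bibitem{ABS}
S.~Arora, B.~Barak, and D.~Steurer.
Subexponential algorithms for unique games and related problems.
{\it Journal of the ACM}, 62(5), (2015).

\bibitem{BB}
I.~Balla and M.~Buci\'c.
Equiangular lines via improved eigenvalue multiplicity.
arXiv preprint, (2024).

\bibitem{BDKS}
I.~Balla, F.~Dr\"axler, P.~Keevash, and B.~Sudakov.
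Equiangular lines and spherical codes in Euclidean space.
{\it Inventiones Mathematicae}, 211, (2018).

\bibitem{CLL}
S.~M.~Cioab\u{a}, F.~Lazebnik, and W.~Li.
On the spectrum of Wenger graphs.
{\it Journal of Combinatorial Theory, Series B}, 107, (2014).

\bibitem{CdV}
Y.~Colin de Verdi\`ere.
Sur un nouvel invariant des graphes et un crit\`ere de planarit\'e.
{\it Journal of Combinatorial Theory, Series B}, 50, (1990).

\bibitem{HSZZ}
M.~Haiman, C.~Schildkraut, S.~Zhang, and Y.~Zhao.
Graphs with high second eigenvalue multiplicity.
{\it Bulletin of the London Mathematical Society}, 54, (2022).

\bibitem{JTYZZ}
Z.~Jiang, J.~Tidor, Y.~Yao, S.~Zhang, and Y.~Zhao.
Equiangular lines with a fixed angle.
{\it Annals of Mathematics}, 194, 729--743, (2021).

\bibitem{Kenyon}
R.~Kenyon.
Tiling a rectangle with the fewest squares.
{\it Journal of Combinatorial Theory, Series A}, 76, (1996).

\bibitem{LP}
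R.~Lyons and Y.~Peres.
{\it Probability on Trees and Networks}.
Cambridge University Press, (2016).

\bibitem{MRS}
T.~McKenzie, P.~M.~R.~Rasmussen, and N.~Srivastava.
Support of closed walks and second eigenvalue multiplicity of graphs.
In {\it Proc. 53rd Annual ACM Symposium on Theory of Computing},
(2021).

\bibitem{Schildkraut}
C.~Schildkraut.
Equiangular lines and large multiplicity of fixed second eigenvalue.
arXiv preprint, (2023).

\bibitem{Woess}
W.~Woess.
{\it Random Walks on Infinite Graphs and Groups}.
Cambridge University Press, (2000).

\end{thebibliography}
\end{document}
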